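# Area-minimizing surfaces with real analytic boundary have finite topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove White's conjecture that a two-dimensional area-minimizing integral current in $\mathbb R^n$ with real analytic boundary has finite topology. In every codimension and for every boundary multiplicity, the singular set is finite and the current is a classical compact branched minimal surface without boundary branch points. Analyticity cannot be replaced by smoothness. We construct a $C^\infty$ simple closed curve in Euclidean $\mathbb R^4$ whose unique minimizer has infinite genus and a set of genuine boundary singularities of Hausdorff dimension one.

## 1. Introduction

Let $T$ be a two-dimensional area-minimizing integral current in an open set $U\subset\mathbb R^n$, $n\ge3$, with $\partial T=Q[\![\Gamma]\!]$. Here $\Gamma$ is an embedded oriented curve and $Q\ge1$ is an integer. A point of $\operatorname{spt}T\setminus\Gamma$ is *regular* if $\operatorname{spt}T$ is a smooth embedded surface near it. Following [DDHM, DNS2, NR], a point of $\Gamma$ is *regular* if one of the following holds near it.

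* **One-sided case.** $T=\sum k_j[\![\Sigma_j]\!]$ with $k_j\geq 1$ and $\sum k_j=Q$. The $\Sigma_j$ are embedded minimal surfaces with boundary $\Gamma$. They meet only along $\Gamma$, where their tangent half-planes are distinct.
* **Two-sided case.** $T=(q+Q)[\![M^+]\!]+q[\![M^-]\!]$ with $q\ge1$, where $M$ is an embedded minimal disc divided by $\Gamma$ into $M^\pm$.

### Previous results

Interior singularities are isolated (Almgren [Alm], Chang [Ch], De Lellis–Spadaro–Spolaor [DSS]). For smooth $\Gamma$ there are no boundary singularities if $n=3$ and $Q=1$ (Hardt–Simon [HS]). There are also none if $\Gamma$ is closed and lies on the boundary of a smooth uniformly convex set (Allard [All] for $Q=1$, De Lellis–Nardulli–Steinbrüchel [DNS2] for all $Q$).

In general, the best known result is that the regular points are open and dense in $\Gamma$. This is due to De Lellis–De Philippis–Hirsch–Massaccesi [DDHM] for $Q=1$ and to Nardulli–Resende [NR] for all $Q$. Fleschler–Resende [FR] extended the latter theorem to all dimensions. For $C^\infty$ boundaries the boundary singular set can have dimension one [DDHM, Theorem 1.8].

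In 1997 White [Wh] proved that classical area-minimizing surfaces have no branch points along real analytic boundaries. He conjectured that a minimizing *current* with real analytic boundary has finite topology; see also the discussions in [DDHM, DDH, DZ]. De Lellis and Zhao [DZ] proved the linearized statement, for multivalued Dirichlet minimizers with $Q=1$. De Lellis, De Philippis and Hirsch [DDH] found a smooth curve bounding a minimizer of infinite topology for a perturbed metric on $\mathbb R^4$. They left open whether this can happen in a Euclidean space.

### New results

**Theorem A.** *Let $\Gamma$ be real analytic and $x\in\Gamma$. In a neighbourhood of $x$ we have $T=T_b+T_0$, where $T_b$ and $T_0$ are area-minimizing,*
$$\partial T_0=0,\qquad \operatorname{spt}T_b\cap\operatorname{spt}T_0\subset\{x\},$$
*and $x$ is a regular boundary point of $T_b$. In particular, the interior and boundary singular points of $T$ have no accumulation point in $U$.*

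**Corollary B (White's conjecture).** *Let $\Gamma_1,\dots,\Gamma_N\subset\mathbb R^n$ be disjoint oriented real analytic simple closed curves. Let $T$ minimize area among integral currents with boundary $\sum Q_i[\![\Gamma_i]\!]$, where $Q_i\ge1$. Then $T$ has finitely many singular points. There are a compact Riemann surface with boundary $\Sigma$, possibly disconnected, and a conformal harmonic map $X:\Sigma\to\mathbb R^n$ without boundary branch points, such that*
$$T=X_\#[\![\Sigma]\!],\qquad \mathbf M(T)=\operatorname{Area}(X).$$
*The map $X|_{\partial\Sigma}$ is an orientation-preserving covering of $\bigcup\Gamma_i$, of degree $Q_i$ over $\Gamma_i$.*

Thus every Federer–Fleming solution for an analytic Jordan curve is a classical Douglas solution. In particular, the least area in genus $g$ is independent of $g$ for large $g$.

Following [DDHM], call a boundary singular point *genuine* if near it there is no decomposition $T=T_b+T_0$ with $\|T\|=\|T_b\|+\|T_0\|$, $\partial T_0=0$, and $T_b$ regular at the point. Theorem A shows that analytic boundaries carry no genuine singularities.

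**Theorem C.** *There is a $C^\infty$ simple closed curve in Euclidean $\mathbb R^4$ whose unique area-minimizing current has no interior singularities and has infinite genus. Its set of genuine boundary singularities has Hausdorff dimension $1$.*

This answers the question of [DDH]. It also disproves [DDHM, Conjecture 1.7], which predicts dimension $0$.

### Method

We use no center manifold. Instead we compare $T$ with the whole family of nearly flat minimal discs containing $\Gamma$, which is parametrized by Björling's formula.

The main point is a unique continuation theorem *modulo this infinite-dimensional family*: if $T$ can be approximated to every order by discs of the family, then it lies in one of them (Sections 4 and 5). The corresponding interior statement for one fixed minimal surface is due to Brena and Decio [BD]. The essential new step is Lemma 4.2, which replaces two discs that approximate $T$ at two scales by one disc that is good at both. It is a nonlinear counterpart of the subtraction of an odd harmonic function in [DZ].

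If the order of approximation is finite, we show that $T$ splits (Section 6). This part follows the pattern of [Ch, DZ], with a monotonicity formula in the style of Weiss [We]. Elsewhere we use Almgren's frequency, in the smoothed form of [DS], and a Gehring-type argument.

## 2. Reduction to flat two-sided points

Besides standard facts about currents [Fed, Sim], the proof of Theorem A uses three known theorems.

**(I)** [Ch, DSS] Near a point $x\in\operatorname{spt}T\setminus\operatorname{spt}\partial T$, the current $T$ is a finite sum, with positive multiplicities, of branched minimal discs. These are embedded away from $x$ and meet only at $x$.

**(II)** [HM], [DNS1, Theorem 2.1 and Proposition 4.1] If $\Gamma$ is $C^{1,\alpha}$, the tangent cone at $x\in\Gamma$ is unique. In the unit ball, the support of the blow-up at scale $r$ has Hausdorff distance $O(r^\beta)$ from the support of the cone, for some $\beta\in(0,1]$. The cone is $\mathbf C^{\rm int}+\mathbf C^b$, where $\partial \mathbf C^{\rm int}=0$ and the two supports meet at most at the origin. The cone $\mathbf C^b$ is either a sum of $Q$ half-planes or has the form
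$$(q+Q)[\![\pi^+]\!]+q[\![\pi^-]\!],\qquad q\ge1,\tag{2.1}$$
where $\pi^\pm$ are the two halves of an oriented plane.

**(III)** [All, DNS2] If $\Gamma$ is $C^{3,\alpha}$ and the density at $x\in\Gamma$ is less than $(Q+1)/2$, then $x$ is a one-sided regular point.

Say that $T$ *splits* at $x\in\Gamma$ if, near $x$, the set $\operatorname{spt}T\setminus\{x\}$ is a disjoint union of two relatively closed sets, the second of which misses $\Gamma$ and accumulates at $x$. Let $T=T'+T''$ be the corresponding decomposition. Then $\partial T''$ is a flat $1$-chain supported at a point, so it vanishes. Both summands are minimizing, and $T''$ has density at least $1$ at $x$.

**Proposition 2.1.** *If $\Gamma$ is real analytic and the tangent cone at $x$ is (2.1), then either $x$ is regular or $T$ splits at $x$.*

*Proof of Theorem A from Proposition 2.1.* If $\mathbf C^{\rm int}\ne0$, then $T$ splits by (II). So by (III) and the proposition, in all cases $x$ is regular or $T$ splits. If $T$ splits, repeat the argument with $T'$. The density drops by at least $1$ each time, so the process ends with a regular $T_b$. The last assertion of the theorem follows from (I), applied to $T_0$ and at interior points of $T$. ∎

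Sections 3–6 prove Proposition 2.1. We take $x=0$, $\pi=\operatorname{span}(e_1,e_2)$ and $\pi^+=\pi\cap\{x_2>0\}$. We write points as $(x_h,x_v)\in\mathbb C\times\mathbb R^{n-2}$ and put $D_r=\{z\in\mathbb C:|z|<r\}$.

After restricting $T$ to a small ball, (II) gives $|x_v|\le C|x_h|^{1+\beta}$ on $\operatorname{spt}T$. By the constancy theorem, near $0$ the horizontal projection of $T$ has multiplicities $q+Q$ and $q$ on the two sides of the projection of $\Gamma$.

## 3. Björling discs and basic estimates

### 3.1. The comparison discs

Let $\gamma$ be the arclength parametrization of $\Gamma$ with $\gamma(0)=0$ and $\gamma'(0)=e_1$. It extends holomorphically near $0$. The dot product on $\mathbb C^n$ is taken complex bilinear, so $\gamma'\cdot\gamma'=1$.

Call a holomorphic map $\nu:D_r\to\mathbb C^n$ *admissible* if it is real on the real axis and
$$\nu\cdot\nu=1,\qquad \nu\cdot\gamma'=0,\qquad \nu(0)=e_2 .$$
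Put $\|\nu\|_r=\max_{1\le j\le3}\sup_{D_r}|\nu^{(j)}|$ and
$$X_\nu(z)=\operatorname{Re}\gamma(z)+\operatorname{Im}\int_0^z\nu .$$
This map is harmonic and equals $\gamma$ on the real axis. It is conformal because $(\partial_1-i\partial_2)X_\nu=\gamma'-i\nu$.

For $z$ near $0$ and $v$ near $e_2$, let
$$\mathcal N(v)=\frac{v^\circ}{\sqrt{v^\circ\cdot v^\circ}},\qquad v^\circ=v-(v\cdot\gamma')\gamma' .$$
This is holomorphic in $(z,v)$ and fixes admissible maps. If $v(z)$ is holomorphic, real on the axis and close to $e_2$, with $v(0)=e_2$, then $\mathcal N(v)$ is admissible.

We always work under a bound $\|\nu\|_r\le K$. Constants $C,c>0$ may depend on $T$ and $K$, and all radii are at most a small $r_0=r_0(T,K)$. Then $DX_\nu=(e_1,e_2)+O(r)$, so $X_\nu(D_r)$ is a graph with slope $O(r)$. Define the height
$$h(\nu,r)=\sup\{|x-X_\nu(z)|:\ z\in D_r,\ x\in\operatorname{spt}T,\ x_h=X_\nu(z)_h\}.$$
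It is nondecreasing in $r$ and at most $Cr^{1+\beta}$. For small $\sigma>0$, the graph property gives
$$|X_\nu-X_{\tilde\nu}|\le\eta\le\sigma r/10\ \text{ on }D_r\quad\Longrightarrow\quad h(\tilde\nu,e^{-\sigma}r)\le h(\nu,r)+C\eta. \tag{3.1}$$

### 3.2. Normal coordinates

For the rest of this section assume
$$\|\nu\|_r\le K,\qquad h(\nu,r)\le\varepsilon r,\qquad 0<\varepsilon\le\sigma^{C_0},$$
where $\sigma$ is small and $C_0$ is a large constant. **We write $f\lesssim g$ for $f\le\sigma^{-C}g$.**

Dilate space and parameter by $1/r$. Then $X=X_\nu$ is defined on $D_1$, and its derivatives of orders $2$ to $4$ are $O(r)$. Let $\mathbb D_k=D_{e^{-k\sigma}}$. Subscripts $j,k\in\{1,2\}$ on $X$ denote partial derivatives, repeated indices are summed, and $\Lambda=|X_1|^2$.

Let $n_l(z)$ be the orthonormal normal frame obtained from $e_3,\dots,e_n$ by projection and the Gram–Schmidt process. We use the coordinates
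$$\Phi(z,u)=X(z)+y,\qquad y=u^ln_l(z),\qquad z\in\mathbb D_1,\quad |u|<\sigma ,$$
and keep the name $T$ for the pulled-back current. Let $\mu$ be its mass measure for the Euclidean metric in $(z,u)$. A subset of the $z$-plane also stands for the cylinder over it.

Let $m=q+Q$ on the upper half-plane and $m=q$ on the lower one. Then
$$|u|\le C\varepsilon\ \text{ on }\operatorname{spt}T,\qquad \partial T=Q[\![\mathbb R\times\{0\}]\!],\qquad z_\#T=m[\![\mathbb D_1]\!],\qquad \mu(D_t)\le Ct^2 .$$
The first property holds because the coordinate region lies over $X(D_1)_h$. The third follows by homotopy to the horizontal projection. The last holds because the part of $T$ over $D_t$ lies in a ball of radius $Ct$ about $0$.

For a unit simple $2$-vector $\xi$ put
$$J=\langle dz^1\wedge dz^2,\xi\rangle,\qquad a=|\xi-e_1\wedge e_2|,\qquad\text{so that}\quad 1-J=a^2/2 .$$
If $a\le1$, define the slope $A=(A_1,A_2)$ by $\xi=J(e_1+A_1)\wedge(e_2+A_2)$, with $A_j$ in the $u$-space. If $a>1$, put $A=0$.

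The excess of a current $T^*$ is $\mathbf e(T^*)=\int(1-J)\,d\|T^*\|$. We write $\mathbf e(B)$ for the excess of $T$ over $B$. Thus $\mu(B)=\int_Bm+\mathbf e(B)$.

**Lemma 3.1.** *(a) Let $B\Subset\mathbb D_1$ be a disc. Let $T^*$ be supported in $\overline B\times\{|u|\le C\varepsilon\}$ and have the same boundary as $T\llcorner B$. Then*
$$\mathbf e(B)\le(1+Cr)\,\mathbf e(T^*)+Cr\varepsilon^2|B|.\tag{3.2}$$

*(b) Let $\mathcal E=\int_{\mathbb D_4}(a+|u|)^3d\mu$. For functions $\psi(z)$ and planar vector fields $Y(z)$ compactly supported in $\mathbb D_4$,*
$$\int\big(|u|^2\operatorname{div}Y+2Y^ju\cdot A_j\big)d\mu=O(\|Y\|_{C^1}\mathcal E),\tag{3.3}$$
$$\int\big(\psi|A|^2+\partial_j\psi\,u\cdot A_j\big)d\mu=O\Big(r\!\int|\psi||u|(|u|+|A|)d\mu+\|\psi\|_{C^1}\mathcal E\Big).\tag{3.4}$$
*If $Y$ is tangent to the real axis, then also*
$$\int\big(\tfrac12|A|^2\operatorname{div}Y-A_j\cdot A_k\,\partial_jY^k\big)d\mu=O\Big(r\!\int(|Y|+|DY|)|u|(|u|+|A|)d\mu+\|Y\|_{C^1}\mathcal E\Big).\tag{3.5}$$

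*(c) For $t\le e^{-2\sigma}$, on $\operatorname{spt}T\cap D_{e^{-\sigma}t}$ we have $|u|^2\lesssim t^{-2}\int_{D_t}|u|^2d\mu$.*

*Proof.* The form $\Lambda\,dz^1\wedge dz^2$ is exact. Hence $T$ minimizes the integral of
$$F(z,u,\xi)=|D\Phi\,\xi|-\Lambda J.$$
Since $\partial_jy=-\Lambda^{-1}(y\cdot X_{jk})X_k+(\Omega_ju)^ln_l$ with $\Omega_j$ antisymmetric, the metric induced on a plane of slope $A$ is
$$g_{jk}=\Lambda\delta_{jk}-2y\cdot X_{jk}+\Lambda^{-1}(y\cdot X_{jk'})(y\cdot X_{kk'})+(A_j+\Omega_ju)\cdot(A_k+\Omega_ku).\tag{3.6}$$
As $\Delta X=0$, for $a\le1$ this gives
$$F/J=\tfrac12|A|^2+A_j\cdot\Omega_ju+\mathsf q_z(u)+O\big((|u|+|A|)^3\big).\tag{3.7}$$
Here $\mathsf q_z$ is a quadratic form, and $\Omega_j$ and $\mathsf q$ are $O(r)$ in $C^1$. The expansion may be differentiated once in each variable.

(a) As a function of $(u,\xi)$, the difference $F-(1-J)$ is $O(r)$ in $C^2$. By (3.7) it vanishes with its gradient at $(0,e_1\wedge e_2)$. Thus $|F-(1-J)|\le Cr(a^2+|u|^2)$ for all $\xi$. Since $\mathbf M(T^*)=\int_Bm+\mathbf e(T^*)$, minimality gives (3.2).

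(b) Identity (3.3) is Stokes' theorem for $|u|^2(Y^1dz^2-Y^2dz^1)$.

The flows of $(0,\psi u)$ and of $(Y,0)$ preserve $\partial T$, so the corresponding first variations of $\int F$ vanish. The first flow changes $(u,A)$ at the rate $(\psi u,\ \psi A+u\otimes\nabla\psi)$. The second changes $(z,A)$ at the rate $(Y,-A\,DY)$, and changes the projected area element at the rate $\operatorname{div}Y$. Insert these rates into (3.7) and use $u\cdot\Omega_ju=0$. The contribution of $\{a>1\}$, and the replacement of $J$ by $1$, are absorbed in $\mathcal E$.

(c) The function $f=|u|^2$ is the squared distance to a minimal surface. The two lowest eigenvalues of its ambient Hessian are $\pm2\kappa|u|/(1\pm\kappa|u|)$, where $\pm\kappa$ are the principal curvatures in the direction $y$. Hence $\operatorname{div}_T\nabla f\ge-Cf$.

Both $f$ and $\nabla f$ vanish on $\Gamma$. So the usual proof of the mean value inequality [Sim, §17] has no boundary terms. It shows that $e^{C\varrho^2}\varrho^{-2}\int_{\mathbf B_\varrho(x)}f\,d\|T\|$ is nondecreasing in $\varrho$, for ambient balls in the coordinate region. Take $\varrho=c\sigma t$. ∎

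### 3.3. Slices

Let $B\Subset\mathbb D_1$ be a disc of radius $\varrho$. Assume that either it is centred on the real axis or its closure misses the axis. For almost every $\varrho$ the slice of $T$ over $\partial B$ is an integral current. Translate and dilate $B$ to $D_1$, and call the resulting slice $T_{\partial B}$. With $\theta$ the polar angle, put
$$\mathbf s=\mathbf s(\varrho)=\mathbf M(T_{\partial B})-T_{\partial B}(d\theta).$$
For concentric discs, the coarea formula gives
$$\int_{\varrho_1}^{\varrho_2}\varrho\,\mathbf s(\varrho)\,d\varrho=\int_{\{\varrho_1<\varrho<\varrho_2\}}\big(|\nabla^T\varrho|-J\big)d\mu\le\mathbf e(\{\varrho_1<\varrho<\varrho_2\}).\tag{3.8}$$

**Lemma 3.2.** *If $\mathbf s\le1$, there are finitely many Lipschitz maps $v_j:[0,L_j]\to\mathbb R^{n-2}$, with $\sum L_j\le2\pi(q+Q)$, of two kinds:*

* *arcs, for which $L_j$ is an odd multiple of $\pi$ and $v_j(0)=v_j(L_j)=0$;*
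* *loops, for which $L_j$ is a positive even multiple of $\pi$ and $v_j$ is periodic.*

*There are $Q$ arcs if $B$ is centred on the axis, and none otherwise. The maps have the following properties.*

*(a) $\sum\int|v_j'|^2\le2\mathbf s(1+\mathbf s)$ and $\sum\int|v_j'|\le\int|du|\,d\|T_{\partial B}\|$.*

*(b) For locally Lipschitz $\varphi(\theta,u)$, with the supremum taken over $|u|\le C\varepsilon/\varrho$,*
$$\Big|T_{\partial B}(\varphi\,d\theta)-\sum\int_0^{L_j}\varphi(\theta,v_j(\theta))\,d\theta\Big|\le C\mathbf s\,\sup\big(|\varphi|+|\partial_\theta\varphi|\big).$$

*(c) Let $U_j$ be a $W^{1,2}$ extension of $v_j$, bounded by $C\varepsilon/\varrho$. For a loop it is defined on the flat cone of radius $1$ and angle $L_j$. For an arc it is defined on the sector of angle $L_j$ and vanishes on the two radii. With $\mathcal D=\sum\int|\nabla U_j|^2$,*
$$2\varrho^{-2}\mathbf e(B)\le(1+Cr)\mathcal D+C\mathbf s^{3/2}+Cr\varepsilon^2.\tag{3.9}$$
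*The same holds for any other finite sum of graphs with the same total boundary and height bound, $\mathcal D$ being its Dirichlet energy.*

*Proof.* By [Fed, 4.2.25], the slice is a mass-additive sum of countably many closed Lipschitz curves and, if $B$ is centred on the axis, $Q$ curves from $(1,0)$ to $(-1,0)$. Parametrize them by arclength as $(\theta_j(s),u_j(s))$, $0\le s\le\ell_j$, and let $L_j=\int\theta_j'$. Then
$$\sum(\ell_j-L_j)=\mathbf s\le1.$$
Each $L_j$ is a multiple of $\pi$, so none is negative. Also $\sum L_j=\int m\,d\theta$.

The curves with $L_j=0$ are closed and have total length at most $\mathbf s$. They bound cones of total mass at most $C\mathbf s^2$.

Start each remaining curve at $\theta_j(0)=0$, and put $v_j(\theta)=u_j(\ell_j\theta/L_j)$. Part (a) follows from $|u_j'|^2\le2(1-\theta_j')$. We also have
$$\int|\theta_j'-L_j/\ell_j|\,ds\le2\mathbf s,\qquad\text{hence}\qquad|\theta_j(s)-L_js/\ell_j|\le2\mathbf s .$$
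This gives (b). It also shows that sliding each curve in the $\theta$ direction onto the graph of $v_j$ sweeps out area at most $2\mathbf s\int|u_j'|\le C\mathbf s^{3/2}$.

The area element of a two-dimensional graph is at most $1+\frac12|\nabla U|^2$. So (3.2), applied to the sum of the graphs, the swept surfaces and the small cones, gives (3.9). Sobolev maps are treated by Lipschitz approximation with the same boundary values. ∎

Expand each $v_j$ in orthonormal eigenfunctions of $-d^2/d\theta^2$, with Dirichlet conditions for arcs and periodic conditions for loops. Write $\lambda^2$ for the eigenvalues, with $\lambda\ge0$, and $c_\lambda$ for the coefficients. Sums run over all modes of all curves. Multiplying each mode by $|z|^\lambda$ gives the harmonic extension. Hence (3.9) holds with
$$\mathcal D=\sum\lambda|c_\lambda|^2.\tag{3.10}$$
All the frequencies $\lambda$ lie in the fixed discrete set $\frac1{(2q+2Q)!}\mathbb Z$.

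### 3.4. Higher integrability up to the boundary

**Lemma 3.3.** *There is a constant $p\in(2,3]$ such that*
$$\int_{\mathbb D_2}a^2d\mu\le C\sigma^{-2}\varepsilon^2,\qquad\int_{\mathbb D_4}a^pd\mu\lesssim\varepsilon^p .$$
*In particular $\mathcal E\lesssim\varepsilon^p$.*

*Proof.* Let $\Psi(z,u)=(z,\chi(z)u)$, where the cutoff $\chi$ vanishes on $D_t$ and equals $1$ outside $D_{t'}$. Over $D_t$ we have $\Psi_\#T=m[\![D_t]\!]$, which has no excess. Everywhere
$$|D\Psi\,\xi|-J\le C(a^2+|u|^2|\nabla\chi|^2).$$
So (3.2) gives $\mathbf e(D_t)\le C\mathbf e(D_{t'}\setminus D_t)+C\varepsilon^2(t'-t)^{-2}$. Hole filling and the standard iteration in the radius prove the first estimate.

Let $M$ and $C_2$ be large constants, let $b_*$ be a small one, and put $b_0=C_2\sigma^{-2}\varepsilon$. We claim that for $b_0\le b\le b_*$ and $t\le e^{-3\sigma}$,
$$\int_{D_t\cap\{a>Mb\}}a^2d\mu\le CM^2\int_{D_{t'}\cap\{b/M<a\le Mb\}}a^2d\mu,\qquad t'=t+\frac{C\varepsilon}{\sigma b}.\tag{3.11}$$

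Let $\mathcal Z$ be the set of $z\in D_t$ such that $\mathbf e(B_\varrho(z))>b^2\varrho^2$ for some $\varrho\le\sigma/10$. By the first estimate, every such radius is at most $C\varepsilon/(\sigma b)$, which is much smaller than $\sigma$.

On $D_t\setminus\mathcal Z$ the measure $\mathbf e$ is at most $Cb^2$ times Lebesgue measure. Suppose $\mathcal W$ is a compact subset of the rectifiable set carrying $T$, lying over $D_t\setminus\mathcal Z$, on which $a>Mb$. Then
$$\tfrac12M^2b^2\mu(\mathcal W)\le Cb^2|z(\mathcal W)|\le Cb^2\mu(\mathcal W),$$
so $\mu(\mathcal W)=0$. Hence the left side of (3.11) is at most $2\mathbf e(\mathcal Z)$.

For $z\in\mathcal Z$, choose such a radius $\varrho$ exceeding half the supremum of all of them. Then $\mathbf e(B_{50\varrho}(z))\le Cb^2\varrho^2$. By Vitali's covering lemma it suffices to prove
$$\int_{B_{10\varrho}(z)\cap\{b/M<a\le Mb\}}a^2d\mu\ge M^{-2}b^2\varrho^2 .$$

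Suppose this fails. Treating the three ranges of $a$ separately, we get $\int_{B_{10\varrho}(z)}a\,d\mu\le Cb\varrho^2/M$. If $|\operatorname{Im}z|\ge2\varrho$, consider discs about $z$ with radii in $(\varrho,2\varrho)$. Otherwise consider discs about $\operatorname{Re}z$ with radii in $(3\varrho,4\varrho)$. By (3.8) and the coarea formula, one of these discs has
$$\mathbf s\le Cb^2,\qquad \sum\int|v_j'|\le Cb/M.$$
For that disc,
$$\sum\lambda|c_\lambda|^2\le\Big(\sum_{\lambda>0}|c_\lambda|^2\Big)^{1/2}\Big(\sum\lambda^2|c_\lambda|^2\Big)^{1/2}\le Cb^2/M .$$
The disc contains $B_\varrho(z)$, so (3.9) gives $b^2\le C(b^2/M+b^3+\varepsilon^2)$. This is false for suitable $M,b_*,C_2$, which proves (3.11).

Now put $b_k=M^{2k}b_0$, $t_0=e^{-3\sigma}$ and $t_{k+1}=t_k-C\varepsilon/(\sigma b_k)$. For $C_2$ large, all the $t_k$ exceed $e^{-4\sigma}$. As long as $b_k\le b_*$, the numbers $I_k=\int_{D_{t_k}\cap\{a>b_k/M\}}a^2d\mu$ satisfy
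$$I_{k+1}\le CM^2(I_k-I_{k+1}).$$
So they decay geometrically, and
$$\int_{\mathbb D_4\cap\{a>b\}}a^2d\mu\lesssim\varepsilon^2(\varepsilon/b)^{c}\qquad(\varepsilon\le b\le2)$$
for some $c\in(0,1]$. Since $a\le2$, integration in $b$ gives the second estimate with $p=2+c/2$. ∎

## 4. A three-circles inequality modulo Björling discs

**Proposition 4.1.** *Given $K$, there are $c_0,r_0,C_1,C>0$ with the following property. Let $r\le r_0$ and $\rho=e^{-2w}r$, and suppose*
$$0<\sigma\le c_0\min\{1,w\},\qquad rw\le1,\qquad 0<\frac{s_-}\rho\le\frac{s_+}r,\qquad\min\Big\{\sigma,\rho,\frac{s_-}{s_+}\Big\}\ge s_+^{c_0}.\tag{4.1}$$
*Let $\nu_+$ and $\nu_-$ be admissible on $D_r$ and $D_\rho$ respectively, with norms at most $K$, and let*
$$h(\nu_+,r)\le s_+,\qquad h(\nu_-,\rho)\le s_- .$$
*Put $r_*=e^{-C_1\sigma}\sqrt{r\rho}$. Then there is an admissible $\nu$ on $D_{r_*}$ with $\|\nu-\nu_+\|_{r_*}\le s_+^{1/2}$ and*
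$$h(\nu,r_*)\le\sigma^{-C}\sqrt{s_+s_-}\;(s_+/s_-)^{Crw}.\tag{4.2}$$

The last condition in (4.1) makes superlinear errors negligible. Indeed, for fixed $c$ and $C$, the quantity $s_+^c\sigma^{-C}\rho^{-C}(s_+/s_-)^C$ is as small as we like once $c_0$ is small. We use this repeatedly. In the terms that are linear in $s_\pm$, we lose powers of $\sigma$ but never a fixed power of $r/\rho$.

### 4.1. One disc for both scales

**Lemma 4.2.** *Under these hypotheses there is an admissible $\nu$ on $D_{e^{-C\sigma}r}$ with*
$$\|\nu-\nu_+\|_{e^{-C\sigma}r}\le s_+^{1/2},\qquad h(\nu,e^{-C\sigma}r)\lesssim s_+,\qquad h(\nu,e^{-C\sigma}\rho)\lesssim s_- .$$

*Proof.* We do not rescale in this proof. The *large disc* and the *small disc* are $D_r$ and $D_\rho$, shrunk by a factor $e^{-C\sigma}$, where $C$ increases finitely many times. Write $[f]_+$ and $[f]_-$ for the mean of $|f|$ over them. Put
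$$X=X_{\nu_+},\qquad X^-=X_{\nu_-},\qquad W(z)=\int_0^z(\nu_--\nu_+),\qquad Z=X^--X=\operatorname{Im}W.$$

**Step 1: $|W|\lesssim s_+$ and $|W'|\lesssim s_+/\rho$ on the small disc.**

Let $\|\cdot\|$ denote the $L^2$ mean on a circle $|z|=t<\rho$. If $f$ is holomorphic and $f(0)=0$, then $\|f\|\le t\|f'\|$ and $\|f\|^2=2\|\operatorname{Im}f\|^2$.

We have $\gamma'\cdot W'=(\nu_++\nu_-)\cdot W'=0$. So the derivatives of $\gamma'\cdot W$ and of $(\nu_++\nu_-)\cdot W$ are bounded by $C|W|$. Since $\gamma'=e_1+O(r)$ and $\nu_\pm=e_2+O(r)$, the first two components of $W$ have norm at most $Cr\|W\|$. Hence
$$\|Z_h\|\le Cr\|W\|.$$

Suppose that $|Z|\le\sigma\rho$ on $D_t$. For $|z|=t$ there is then $z'\in D_r$ with $X(z')_h=X^-(z)_h$ and $|z'-z|\le2|Z_h(z)|$. Because $q\ge1$, some point of $\operatorname{spt}T$ has this horizontal projection. So $|X^-(z)-X(z')|\le2s_+$, and therefore $|Z|\le2s_++C|Z_h|$.

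It follows that $\|W\|\le Cs_++Cr\|W\|$, so $\|W\|\le Cs_+$. As $|W'|\le1$, this gives $|W|\le Cs_+^{2/3}<\sigma\rho/2$ on $\overline D_t$. By continuity in $t$, the bound $\|W\|\le Cs_+$ holds for all $t<\rho$. Cauchy's estimates finish the step.

**Step 2: a holomorphic function on the large disc.**

Use the normal coordinates of $X$. Let $S(z)$ be the signed sum of the vectors $y$ in the fibre of $T$ over $z$; that is, $S\,dz=z_\#(yJ\mu)$. By the area formula $S\in L^1$, and $\int_{D_t}|S|\le Cs_+t^2$.

Let $\psi$ be a smooth $\mathbb R^n$-valued function, compactly supported in the large disc and *vanishing on the real axis*. The ambient vector field $\psi(z(x))$ vanishes on $\Gamma$, so the first variation of $T$ along it is zero. On a plane of slope $A$, the integrand per unit projected area is
$$\sqrt{\det g}\,g^{jk}(X_j+y_j)\cdot\psi_k,$$
where $y_j$ is the derivative of $y$ along the plane and $\psi_k=\partial_k\psi$. By (3.6),
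$$\sqrt{\det g}\,g^{jk}=\delta_{jk}+2\Lambda^{-1}y\cdot X_{jk}+O\big((|u|+|A|)^2\big).$$
Lemma 3.3 gives $\int(a+|u|)^2d\mu\lesssim s_+^2$. This controls the quadratic terms and the set $\{a>1\}$. Hence
$$\Big|\int\big(X_j\cdot\psi_j+y_j\cdot\psi_j+2\Lambda^{-1}(y\cdot X_{jk})X_j\cdot\psi_k\big)J\,d\mu\Big|\lesssim s_+^2\|\nabla\psi\|_\infty .$$

The first term equals $\int m\,\nabla X\cdot\nabla\psi\,dz$. It vanishes because $X$ is harmonic and $\psi=0$ on the axis. To the second term apply Stokes' theorem with the form $y\cdot(\psi_1dz^2-\psi_2dz^1)$. We obtain
$$\Big|\int\big(S\cdot\Delta\psi-2\Lambda^{-1}(S\cdot X_{jk})X_j\cdot\psi_k\big)dz\Big|\lesssim s_+^2\|\nabla\psi\|_\infty .\tag{4.3}$$

For a planar vector field $\xi$, identified with $\xi^1+i\xi^2$, put
$$(\mathcal L\xi)_{jk}=\partial_j\xi^k+\partial_k\xi^j-\delta_{jk}\operatorname{div}\xi .$$
Then $(\mathcal L\xi)_{11}+i(\mathcal L\xi)_{12}=2\bar\partial\xi$. Since $X$ is harmonic, direct differentiation gives
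$$\Delta(\xi^jX_j)=\partial_k\big((\mathcal L\xi)_{jk}X_j\big).\tag{4.4}$$

The tensor $S\cdot X_{jk}$ is symmetric and trace-free. So the Cauchy transform gives a solution of
$$(\mathcal L\xi)_{jk}=2\Lambda^{-1}S\cdot X_{jk}$$
on the large disc. The mean of $|\xi|$ over $D_t$ is at most $C\int|S|/\max\{t,|z|\}\,dz\le Cs_+$. Thus $[\xi]_\pm\le Cs_+$.

Put $Y=S+\xi^jX_j$. By (4.3) and (4.4), $|\int Y\cdot\Delta\psi|\lesssim s_+^2\|\nabla\psi\|_\infty$ whenever $\psi$ vanishes on the axis. The odd part
$$Y^o(z)=\tfrac12\big(Y(z)-Y(\bar z)\big)$$
therefore satisfies this estimate for *all* test functions $\psi$.

By the Hahn–Banach theorem, $\Delta Y^o$ is the divergence of a measure of mass $\lesssim s_+^2$. Subtract the corresponding potential and take odd parts. This gives an odd harmonic function within $L^1$ distance $\lesssim rs_+^2$ of $Y^o$. Write it as $\operatorname{Im}B$, where $B$ is holomorphic on the large disc and real on the axis. Interior estimates and (4.1) give
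$$|B'|\lesssim s_+/r\ \text{ on the large disc},\qquad[Y^o-\operatorname{Im}B]_-\le s_- .\tag{4.5}$$

**Step 3: identification of $B$ on the small disc.**

Split $Z=Z^\perp+\zeta^jX_j$ into its normal and tangential parts. Let $x=X(z)+y\in\operatorname{spt}T$, with $z$ in the small disc. By Step 1, $x_h=X^-(z')_h$ for some $z'$ with $|z'-z|\lesssim s_+$. Then $|x-X^-(z')|\le s_-$. Project the identity
$$y=(x-X^-(z'))+Z(z')+(X(z')-X(z))$$
onto the normal space at $z$. This gives $|y-Z^\perp(z)|\lesssim s_-+s_+^2/\rho$. Therefore
$$[S-mZ^\perp]_-\lesssim s_- .$$

Both $X$ and $X+Z$ are conformal. So the trace-free part of $X_j\cdot Z_k+X_k\cdot Z_j$ is $O(|\nabla Z|^2)$. Equivalently,
$$(\mathcal L\zeta)_{jk}=2\Lambda^{-1}Z^\perp\cdot X_{jk}+O(|\nabla Z|^2).$$
Since $\zeta=0$ on the axis, $\mathcal L(m\zeta)=m\mathcal L\zeta$. Thus $[\bar\partial(\xi-m\zeta)]_-\lesssim s_-$. Another Cauchy transform gives a holomorphic function $\chi$ on the small disc with
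$$[\xi-m\zeta-\chi]_-\lesssim s_-,\qquad\text{and hence}\qquad|\chi(0)|\le[\chi]_-\lesssim s_+ .$$
Consequently $[Y-mZ-\chi^jX_j]_-\lesssim s_-$.

We now take odd parts. Since $Z$ is odd, $(mZ)^o=\bar mZ$, where $\bar m=q+Q/2$. Write $\chi=f+ig$ with $f,g$ holomorphic and real on the axis. Then
$$\chi^jX_j=\operatorname{Re}\big(\chi(\gamma'-i\nu_+)\big)=\operatorname{Re}(f\gamma'+g\nu_+)+\operatorname{Im}V_-,\qquad V_-=f\nu_+-g\gamma' .$$
The first summand is even and the second is odd. By (4.5), $[\operatorname{Im}(B-\bar mW-V_-)]_-\lesssim s_-$. Interior estimates give
$$|B'-\bar mW'-V_-'|\lesssim s_-/\rho\quad\text{on the small disc.}\tag{4.6}$$
Also $V_-(0)$ is real and $|V_-(0)|\lesssim s_+$.

**Step 4: removal of the tangential term.**

On the *large* disc, define $V=v_1\gamma'+v_2\nu_+$ by
$$V'\cdot\gamma'=B'\cdot\gamma',\qquad V'\cdot\nu_+=B'\cdot\nu_+,\qquad V(0)=V_-(0).$$
This is the linear holomorphic system
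$$v_1'+(\nu_+'\cdot\gamma')v_2=B'\cdot\gamma',\qquad v_2'+(\gamma''\cdot\nu_+)v_1=B'\cdot\nu_+,$$
whose coefficients are bounded. Its solution is real on the axis. Gronwall's inequality along rays gives $|V'|\lesssim s_+/r$.

We have $W'\cdot\gamma'=0$ and $W'\cdot\nu_+=-\frac12W'\cdot W'$. So by (4.6) and Step 1, on the small disc $V-V_-$ solves the same system with zero initial value and with right side $\lesssim s_-/\rho$. Hence $|V'-V_-'|\lesssim s_-/\rho$ there.

The holomorphic function $b=(B'-V')/\bar m$ therefore satisfies
$$|b|\lesssim s_+/r\ \text{ on the large disc},\qquad|b-(\nu_--\nu_+)|\lesssim s_-/\rho\ \text{ on the small disc}.$$
In particular $|b(0)|\lesssim s_-/\rho\le s_+/r$.

Set $\nu=\mathcal N(\nu_++b-b(0))$. It is admissible. It satisfies $|\nu-\nu_+|\lesssim s_+/r$ on the large disc and $|\nu-\nu_-|\lesssim s_-/\rho$ on the small disc. Integration and (3.1) give the two height bounds. Cauchy's estimates and (4.1) give the bound on $\|\nu-\nu_+\|_{e^{-C\sigma}r}$. ∎

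### 4.2. Proof of Proposition 4.1

By Lemma 4.2 we may assume $\nu_+=\nu_-=\nu$. This multiplies both radii by $e^{-C\sigma}$ and both numbers $s_\pm$ by $\sigma^{-C}$. It replaces $K$ by $K+1$ and $c_0$ by $2c_0$.

Rescale as in Section 3.2, with $\varepsilon_\pm=s_\pm/r$ and $\varepsilon=\varepsilon_+$. Let $\phi$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,-\sigma]$ and to $0$ on $[0,\infty)$, with $|\phi'|+|\phi''|\lesssim1$. Let $\omega=-\phi'$. Put
$$t_+=-5\sigma,\qquad t_0=t_+-w,\qquad t_-=t_+-2w.$$
For $t\in[t_-,t_+]$, evaluate $\phi$ and $\omega$ at $\log|z|-t$. With $A_{\rm rad}=z^jA_j/|z|$, define
$$H=\int\omega\frac{|u|^2}{|z|^2}d\mu,\qquad d=\int\omega\frac{u\cdot A_{\rm rad}}{|z|}d\mu,\qquad R=\int\omega|A_{\rm rad}|^2d\mu,$$
$$G=\int\omega|A|^2d\mu,\qquad D=\int\phi|A|^2d\mu,\qquad P=\int\phi|u|^2d\mu .$$
Let $g=H+\varepsilon_-^2$. Then $d^2\le gR$ and $g(t_\pm)\lesssim\varepsilon_\pm^2$.

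By Lemma 3.3 and (4.1), every error of the form $\sigma^{-C}e^{Cw}\mathcal E$ is at most $re^{2t}\varepsilon_-^2$. Identity (3.3), with $Y=\omega z/|z|^2$ and with $Y=\phi z$, therefore gives
$$g'=2d+O(rg),\qquad P\le Ce^{2t}(g+D).\tag{4.7}$$
Identity (3.4) with $\psi=\phi$ gives $D-d=O(r(g+D))$. Thus
$$0\le D\le2d+Crg.\tag{4.8}$$
Identity (3.4) with $\psi=\omega$, and (3.5) with $Y=\phi z$, now give
$$d'=G+O\big(r(g+\sqrt{gG})\big),\qquad G=2R+O\big(r(g+\sqrt{gG})\big).$$
Hence $G\le C(R+g)$ and $d'\ge2R-Cr(g+\sqrt{gR})$.

Put $I=d/g$ and $x=\sqrt{R/g}\ge|I|$. Since $x^2-I^2\ge(x-|I|)^2$,
$$I'\ge2x^2-2I^2-Cr(1+x)\ge-Cr(1+|I|).$$
By (4.8), $I\ge-Cr$. So $(\log(1+I))'\ge-Cr$, and
$$1+I(t)\le\kappa\,(1+I(t+w)),\qquad\kappa=e^{Crw}=1+O(rw).$$
Integrate this over $[t_-,t_0]$, using $(\log g)'=2I+O(r)$. We get
$$(1+\kappa)\log g(t_0)\le\log g(t_-)+\kappa\log g(t_+)+Crw(1+w).$$
As $s_+/s_-\ge e^{2w}$, it follows that
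$$g(t_0)^{1/2}\lesssim\sqrt{\varepsilon_+\varepsilon_-}\,(s_+/s_-)^{Crw}.\tag{4.9}$$

Finally, $g'\ge-Crg$, so $g\le2g(t_0)$ on $[t_0-\sigma,t_0]$. The function $D$ is nondecreasing, and $D\le g'+Crg$ by (4.7) and (4.8). Hence $\sigma D(t_0-\sigma)\le Cg(t_0)$. By (4.7), $P(t_0-\sigma)\lesssim e^{2t_0}g(t_0)$.

Lemma 3.1(c) now gives $|u|^2\lesssim g(t_0)$ on the part of $\operatorname{spt}T$ over $D_{e^{t_0-3\sigma}}$. Together with (4.9), this proves (4.2). ∎

## 5. Contact of infinite order

**Proposition 5.1.** *Suppose there is a $K$ such that, for every $N$, some admissible $\nu$ satisfies $\|\nu\|_r\le K-1$ and $h(\nu,r)\le r^N$ for all small $r$. Then $0$ is a two-sided regular point.*

*Proof.* For small $r$, define the nondecreasing function
$$E(r)=\inf\{h(\nu,r):\ \nu\text{ admissible on }D_r,\ \|\nu\|_r\le K-r\}.$$
If $E(r)=0$ for some $r$, Montel's theorem and (3.1) give a $\nu$ with $h(\nu,r/4)=0$. Then, near $0$, $T$ is supported in an embedded minimal disc containing $\Gamma$. The constancy theorem finishes the proof in this case.

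Otherwise $L(t)=-\log E(e^{-t})$ is finite and nonnegative on a half-line $[t_*,\infty)$, and $L(t)/t\to\infty$. We derive a contradiction.

*Choice of a scale.* Let $\psi(t)=t-t^{5/6}$. For $t_*$ large we have $\frac12\le\psi'\le1$ and $\psi''=\frac5{36}t^{-7/6}$. Let $\tau_k=2^k$. Choose $t_k\ge t_*$ at which $L-\tau_k\psi$ is within $1$ of its infimum. Since $L$ is finite and nonnegative, $t_k\to\infty$.

The product $\prod_{k\ge2}(1-k^{-2})$ is positive. So $\psi(t_{k-1})\le(1-k^{-2})\psi(t_k)$ for infinitely many $k$. For these $k$, the choice of $t_{k-1}$ gives
$$L(t_k)\ge\tau_{k-1}\big(\psi(t_k)-\psi(t_{k-1})\big)-1\ge c\,\tau_kt_k/k^2 .$$
We drop the index. We thus have a sequence along which $\tau,t\to\infty$ and
$$L(t)\ge\frac{c\,\tau t}{(\log\tau)^2},\qquad L(t')\ge L(t)+\tau\big(\psi(t')-\psi(t)\big)-1\quad\text{for all }t'\ge t_* .\tag{5.1}$$

*Application of Proposition 4.1.* Set
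$$\sigma=\tau^{-1},\qquad w=t^{2/3}\tau^{-1/3},\qquad r=e^{-t+w+C_1\sigma},\qquad\rho=e^{-2w}r,$$
$$\log s_\pm=-L(t)-\tau\big(\psi(t\mp w)-\psi(t)\big)+C_1+2 .$$
By (5.1), $E(r)<s_+$ and $E(\rho)<s_-$. Choose $\nu_\pm$ accordingly from the definition of $E$.

We check (4.1). We have $\sigma/w\to0$ and $rw\to0$. Also
$$2w\le\tau w\le\log(s_+/s_-)\le2\tau w=2(\tau t)^{2/3}.$$
By (5.1), each of $\log(1/\sigma)$, $\log(1/\rho)$ and $\tau w$ is $o(L(t))$. On the other hand $\log(1/s_+)=(1-o(1))L(t)$. So (4.1) holds far along the sequence.

We obtain an admissible $\nu$ on $D_{r_*}$, where $r_*=e^{-t}$. Since $r-r_*\ge\sigma\rho\ge s_+^{1/2}$,
$$\|\nu\|_{r_*}\le K-r+s_+^{1/2}\le K-r_* .$$
Thus $E(e^{-t})\le h(\nu,r_*)$. Taking logarithms in (4.2) gives
$$\frac\tau2\big(\psi(t+w)+\psi(t-w)-2\psi(t)\big)\le C\log\tau+Cr\tau w^2 .$$
The left side is at least $c\,\tau w^2t^{-7/6}=c\,\tau^{1/3}t^{1/6}$. The last term can be absorbed, because $r\le e^{-t/2}$. We get $\tau^{1/3}t^{1/6}\le C\log\tau$, a contradiction. ∎

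## 6. Contact of finite order

The *order* of an admissible $\nu$ is
$$\alpha(\nu)=\sup\{\alpha:\ h(\nu,r)=O(r^\alpha)\}\in(1,\infty].$$

**Proposition 6.1.** *Suppose $\alpha=\alpha(\nu)<\infty$. Then either $T$ splits at $0$, or $\alpha$ is an integer and there is an admissible $\nu^*$ with $\nu^*-\nu=O(z^{\alpha-1})$ and $\alpha(\nu^*)>\alpha$.*

*Proof.* Use the unscaled normal coordinates of $X_\nu$, and write $z=\rho e^{i\theta}$. Apply Section 3 at every small scale, with $\sigma$ fixed. For every small $\eta>0$, with constants depending on $\eta$,
$$|u|\le C\rho^{\alpha-\eta}\ \text{ on }\operatorname{spt}T,\qquad\mathbf e(D_r)\le Cr^{2\alpha-2\eta},\qquad\Big(r^{-2}\!\int_{D_r}a^pd\mu\Big)^{1/p}\le Cr^{\alpha-1-\eta}.\tag{6.1}$$
Put $\delta=\frac1{10}\min\{1,\alpha-1\}$. Until further notice take $\eta=\delta/10$.

**Step 1: a monotonicity formula.**

Let $T_r$ be the slice of $T$ at $\rho=r$. For almost every $r$ define
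$$D(r)=2r^{-2\alpha}\mathbf e(D_r),\qquad H(r)=r^{-2\alpha}T_r(|u|^2d\theta),\qquad G(r)=2r^{2-2\alpha}\mathbf s(r),$$
and put $W=D-\alpha H$. Let $u_\rho=\rho\langle du\wedge d\theta,\vec T\rangle$. The components of $u_\rho$ are components of the unit $2$-vector $\vec T$ that do not involve the radial direction. Hence
$$|u_\rho|^2\le1-|\nabla^T\rho|^2\le2(1-|\nabla^T\rho|).$$
By (3.8) and Stokes' theorem, the following identities hold as measures in $r$:
$$dD=(G-2\alpha D)\frac{dr}r+\rho_\#\big(2\rho^{-2\alpha}(1-|\nabla^T\rho|)\mu\big),$$
$$dH=-2\alpha H\frac{dr}r+\rho_\#\big(2\rho^{-2\alpha-1}u\cdot u_\rho\,\mu\big).$$
Also $\rho_\#(\rho^{-2\alpha-2}|u|^2J\mu)=H\,dr/r$. Completing the square gives
$$dW\ge\mathfrak m-\mathfrak r+(G-2\alpha D+\alpha^2H)\frac{dr}r,\tag{6.2}$$
where
$$\mathfrak m=\rho_\#\big(\rho^{-2\alpha}|u_\rho-\alpha u/\rho|^2\mu\big),\qquad\mathfrak r=\alpha^2\rho_\#\big(\rho^{-2\alpha-2}|u|^2(1-J)\mu\big).$$
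By (6.1), $\mathfrak r((0,r))\le Cr^\delta$.

Call $r$ *good* if $G(r)\le r^{-\delta}$. By (3.8) and (6.1), there are arbitrarily small good radii. At a small good radius, $\mathbf s\le r^{2\alpha-2-\delta}$, so Lemma 3.2 applies. Let $f_j^r=r^{1-\alpha}v_j$, and now let $c_\lambda$ denote the Fourier coefficients of the $f_j^r$. Lemma 3.2 and (3.10) give
$$G\ge\sum\lambda^2|c_\lambda|^2-Cr^\delta,\qquad H=\sum|c_\lambda|^2+O(r^\delta),\qquad D\le\sum\lambda|c_\lambda|^2+Cr^\delta .$$
At good radii define
$$\Delta(r)=\sum(\lambda-\alpha)^2|c_\lambda|^2+\Big|D-\sum\lambda|c_\lambda|^2\Big| .$$
The frequencies lie in a fixed discrete set, so $|\lambda-\alpha|\le C(\lambda-\alpha)^2$. Therefore
$$G-2\alpha D+\alpha^2H\ge\Delta-Cr^\delta,\qquad|W|\le C(\Delta+r^\delta).\tag{6.3}$$
At the other radii, $D+|H|\le Cr^{-2\eta}(1+\mathbf s)=o(G)$. So (6.3) holds there too, with $\Delta=G/2$.

For a suitable $C$ and some $\kappa\in(0,\delta]$, the function $\widetilde W=W+\mathfrak r((0,r))+Cr^\delta$ thus satisfies
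$$d\widetilde W\ge\mathfrak m+(\Delta+r^\delta)\frac{dr}r\ge\kappa|\widetilde W|\frac{dr}r .$$
Hence both $r^{-\kappa}\widetilde W$ and $r^\kappa\widetilde W$ are nondecreasing. The first fact gives $\widetilde W\le Cr^\kappa$. Now use (6.1) again, with $\eta<\kappa/2$. It shows that $r^\kappa\widetilde W\to0$ along good radii, so the second fact gives $\widetilde W\ge0$. We conclude that
$$\mathfrak m((0,r))+\int_0^r\Delta(t)\frac{dt}t\le Cr^\kappa .\tag{6.4}$$

**Step 2: the limit curves.**

For a Lipschitz function $\varphi$ on $S^1\times\mathbb R^{n-2}$, put $\mathfrak a_r(\varphi)=T_r\big(\varphi(\theta,u/r^\alpha)\,d\theta\big)$. The form $d\theta$ vanishes on $\partial T$. So Stokes' theorem, applied first to smooth $\varphi$, gives
$$|\mathfrak a_r(\varphi)-\mathfrak a_{r'}(\varphi)|\le\operatorname{Lip}(\varphi)\int_{\{r'<\rho<r\}}\rho^{-\alpha-1}|u_\rho-\alpha u/\rho|\,d\mu .$$
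Apply the Cauchy–Schwarz inequality and (6.4) on dyadic annuli. It follows that a limit $\mathfrak a_0(\varphi)$ exists, and
$$|\mathfrak a_r(\varphi)-\mathfrak a_0(\varphi)|\le C\operatorname{Lip}(\varphi)\,r^{\kappa/2}.\tag{6.5}$$

By (6.4) there are radii $r_i\to0$, necessarily good, with $\Delta(r_i)\to0$. We may assume that the number of curves and the lengths $L_j$ do not depend on $i$.

The modes of $f_j^{r_i}$ with $\lambda\ne\alpha$ tend to zero in $W^{1,2}$. By Lemma 3.2(b) and (6.5), with $\varphi(\theta,v)=|v|$, the $f_j^{r_i}$ are bounded in $L^1$. So a subsequence converges in $W^{1,2}$ to curves $f_j$ with $f_j''=-\alpha^2f_j$. Moreover
$$\mathfrak a_0(\varphi)=\sum_j\int_0^{L_j}\varphi(\theta,f_j(\theta))\,d\theta,\qquad D(r_i)\to\alpha\sum_j\int|f_j|^2=:\mathcal D_0 .\tag{6.6}$$
The number $\mathcal D_0$ is the total Dirichlet energy of the harmonic functions $F_j=\rho^\alpha f_j(\theta)$ on $\{\rho<1\}$.

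Let $\mathcal G\subset S^1\times\mathbb R^{n-2}$ be the union of the graphs of the $f_j$. It is compact, and it contains the endpoints $(0,0)$ and $(\pi,0)$ of the arcs.

**Step 3: convergence of supports.**

We claim that for some $\kappa'\in(0,1)$,
$$\operatorname{dist}\big((\theta,u/\rho^\alpha),\mathcal G\big)\le C\rho^{\kappa'}\quad\text{on }\operatorname{spt}T\setminus\{0\}.\tag{6.7}$$

Let $\varphi=\operatorname{dist}(\cdot,\mathcal G)$, so that $\mathfrak a_0(\varphi)=0$. Multiply $r^{-1}\rho^\alpha\varphi(\theta,u/\rho^\alpha)$ by a cutoff that is supported in $r/2<\rho<2r$ and equals $1$ near $\rho=r$. Then dilate space by $1/r$. The result is a Lipschitz function $g\ge0$ vanishing on $\Gamma$. By (6.5) and (6.1), on the dilated current,
$$\|g\|_{L^1}\le Cr^{\alpha-1+\kappa/2},\qquad\|\nabla^Tg\|_{L^p}\le Cr^{\alpha-1-\eta}.$$
In the first estimate, (6.5) bounds $\int gJ\,d\mu$, and (6.1) bounds $\int g(1-J)\,d\mu$.

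Let $V(t)=\mu(\{g>t\})$. For almost every $t>0$, the boundary of $T\llcorner\{g>t\}$ is, up to sign, the slice of $T$ at $g=t$. Minimality and the isoperimetric inequality give $V(t)^{1/2}\le C\,\mathbf M\langle T,g,t\rangle$. Integrating from $t$ to $t+s$, we get
$$s\,V(t+s)^{1/2}\le C\|\nabla^Tg\|_{L^p}V(t)^{1-1/p}.$$
Since $p>2$, the De Giorgi–Stampacchia iteration yields
$$\sup_{\operatorname{spt}T}g\le t+C\|\nabla^Tg\|_{L^p}V(t)^{1/2-1/p}.$$
Take $t=r^{\alpha-1+\kappa/4}$, so that $V(t)\le Cr^{\kappa/4}$. Choosing $\eta<\frac\kappa4\big(\frac12-\frac1p\big)$ proves (6.7).

**Step 4: the limit curves do not cross.**

Suppose that two local branches of the curves $f_j$, possibly of the same curve, meet over an angle $\theta_0$. Suppose also that at least one of them is defined on both sides of $\theta_0$. We claim that they coincide near $\theta_0$ wherever both are defined.

If they do not, take a small disc in $\{\frac14<\rho<\frac12\}$ centred on the ray $\theta=\theta_0$. The two corresponding harmonic branches agree on the ray. Taking one branch on one side and the other branch on the other side gives a Lipschitz function on the disc. By unique continuation it is not harmonic. Replacing it by its harmonic extension preserves the boundary of the total graph and lowers the energy by some $\delta_0>0$.

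Make this replacement in the graphs of the maps
$$F_j+\chi(\rho)\,(f_j^{r_i}-f_j),$$
where $\chi=0$ for $\rho\le\frac12$ and $\chi(1)=1$. These maps have boundary values $f_j^{r_i}$, and their total energy tends to $\mathcal D_0$. After multiplying by $r_i^{\alpha-1}$, Lemma 3.2(c) gives $D(r_i)\le\mathcal D_0-\delta_0+o(1)$. This contradicts (6.6).

**Step 5: conclusion.**

Each arc has the form $f_j=c_j\sin\alpha\theta$. Since $\alpha>1$, all arcs vanish at the interior angle $\pi/\alpha\in(0,\pi)$. By Step 4, all the $c_j$ equal one vector $c$.

Suppose $c\ne0$ and $\alpha\notin\mathbb Z$. Then $\sin\alpha\pi\ne0$, so each arc has $L_j\ge3\pi$. Two of its branches over $(0,\pi)$ differ by
$$c\sin\alpha(\theta+2\pi)-c\sin\alpha\theta=2c\,\sin(\alpha\pi)\cos\alpha(\theta+\pi).$$
This function has an isolated zero in $(0,\pi)$, because $\alpha>1$. That contradicts Step 4.

Hence $c=0$ or $\alpha\in\mathbb Z$. In both cases $c\sin\alpha\theta$ is single-valued on $S^1$. Let $\mathcal K$ be its graph. Every arc lies in $\mathcal K$. By Step 4 and analyticity in $\theta$, a loop that meets a curve contained in $\mathcal K$ is itself contained in $\mathcal K$.

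*Case 1: some loop is not contained in $\mathcal K$.* The curves contained in $\mathcal K$ and the remaining curves form two disjoint compact sets. The second contains neither $(0,0)$ nor $(\pi,0)$. By (6.7), near $0$ the set $\operatorname{spt}T\setminus\{0\}$ separates accordingly into two relatively closed sets, and the second one misses $\Gamma$. By (6.6), it accumulates at $0$. So $T$ splits.

*Case 2: $\mathcal G\subset\mathcal K$.* Then (6.7) gives
$$u=c\,\rho^\alpha\sin\alpha\theta+O(\rho^{\alpha+\kappa'})\quad\text{on }\operatorname{spt}T.$$
By the definition of $\alpha$ we have $c\ne0$. So $\alpha$ is an integer, and $\alpha\ge2$. Regard $c$ as a vector in $\{0\}\times\mathbb R^{n-2}$, and put
$$\nu^*=\mathcal N(\nu+\alpha c\,z^{\alpha-1})=\nu+\alpha c\,z^{\alpha-1}+O(z^\alpha).$$
Then $X_{\nu^*}=X_\nu+c\operatorname{Im}z^\alpha+O(|z|^{\alpha+1})$. Since $n_l(z)=e_{l+2}+O(|z|)$, we obtain $h(\nu^*,r)=O(r^{\alpha+\kappa'})$. ∎

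*Proof of Proposition 2.1.* Suppose $T$ does not split. Start from $\nu_0=\mathcal N(e_2)$ and apply Proposition 6.1 repeatedly. Either we reach a $\nu_i$ of infinite order, or the orders $\alpha_i$ form a strictly increasing infinite sequence of integers.

In the second case $\nu_{i+1}-\nu_i=O(z^{\alpha_i-1})$. So the $3$-jets of the $\nu_i$ at $0$ are eventually constant. Hence there is one $K$ such that each $\nu_i$ satisfies $\|\nu_i\|_r\le K-1$ for all sufficiently small $r$.

In both cases Proposition 5.1 applies, and $0$ is regular. ∎

This completes the proof of Theorem A.

## 7. Proof of Corollary B

The support of $T$ is compact. By Theorem A and (I), the singular set is finite. Moreover, near each of its points, $\operatorname{spt}T$ is a finite union of branched discs and of embedded half-discs with edge on $\Gamma=\bigcup\Gamma_i$. These meet only at that point or along the common edge. The half-discs are smooth up to the edge, by boundary regularity for the minimal surface system.

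Use these discs and half-discs as separate charts. This gives a compact oriented surface with boundary $\Sigma_0$, and a branched minimal immersion of $\Sigma_0$ onto $\operatorname{spt}T$. The map is injective away from $\partial\Sigma_0$ and a finite set, and it is an immersion along $\partial\Sigma_0$. By the constancy theorem, the multiplicity of $T$ is constant on each component of $\Sigma_0$. Take that many copies of each component.

By Theorem A, the type of the regular part $T_b$, one-sided or two-sided, is locally constant along $\Gamma$.

* Over a one-sided $\Gamma_i$, the boundary already covers $\Gamma_i$ positively with degree $Q_i$.
* Over a two-sided $\Gamma_i$, there are $q+Q_i$ positively oriented boundary circles and $q$ negatively oriented ones, each mapped diffeomorphically onto $\Gamma_i$. Glue the negative circles to $q$ of the positive ones. The map is a smooth minimal immersion across the seams, because $M^+\cup M^-$ is smooth.

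The resulting compact surface $\Sigma$, with the induced conformal structure, has all the stated properties. ∎

## 8. A smooth counterexample: proof of Theorem C

We take a double cover of the unit disc with infinitely many branch points. We then shear it so that one of its two boundary sheets continues holomorphically across the circle.

**The data.** Let $E\subset S^1$ be a symmetric Cantor set whose $k$-th stage consists of $2^k$ equal arcs of total length $(k+1)^{-2}$. It has measure zero and Hausdorff dimension $1$. Its complementary arcs $I$ satisfy Carleson's condition $\sum|I|\log(1/|I|)<\infty$, since stage $k$ contributes $O(k^{-2})$.

By a theorem of Taylor and Williams [TW], for any such set there is $F\in C^\infty(\overline D_1)$, holomorphic in $D_1$, whose zero set is exactly $E$ and all of whose derivatives vanish on $E$.

Choose a sequence $\zeta_j\in E$ that has every point of $E$ as a cluster point. Let $B$ be the Blaschke product with simple zeros at $a_j=(1-2^{-j})\zeta_j$, $j\ge1$. On $S^1$, and on the circles $|z|=t_k:=1-3\cdot2^{-k}$ with $k\ge2$, we have $|z-a_j|\ge2^{-j-2}$. Hence $|z-a_j|\ge\frac15\operatorname{dist}(z,E)$ there. On these circles, therefore,
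$$|B'/B|\le\sum_j\frac{1-|a_j|^2}{|z-a_j|^2}\le C\operatorname{dist}(z,E)^{-2}.\tag{8.1}$$

On each arc of $S^1\setminus E$ write $B=e^{i\vartheta}$ with $\vartheta$ real. Then $\vartheta'=\sum(1-|a_j|^2)|z-a_j|^{-2}$. So every derivative of $\vartheta$ of positive order is bounded by a constant times a power of $1/\operatorname{dist}(z,E)$.

Define $d=Fe^{i\vartheta/2}$ on $S^1\setminus E$ and $d=0$ on $E$. Since $F$ vanishes to infinite order on $E$, we have $d\in C^\infty(S^1)$. Also $d^2=F^2B$.

Split the Fourier series as $d=d_++d_-$. Here $d_+$ extends holomorphically inside the circle and $d_-$ outside, and both are smooth up to the circle.

**The current.** In $\mathbb C^2$ let
$$V=\{(z,\,-d_+(z)+F(z)v):\ |z|<1,\ v^2=B(z)\},\qquad A=\{(z,d_-(z)):\ 1<|z|<2\}.$$
The set $V$ is a connected embedded complex curve. It is a double cover of the disc with infinitely many simple branch points, so it has infinite genus.

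By (8.1) and the flatness of $F$ on $E$, the sheets of $V$ over the circles $|z|=t_k$ have uniformly bounded slope. The area of $V\cap\{|z|<t_k\}$ is the integral of the Kähler form, so by Stokes' theorem it is bounded in $k$. The boundary curves converge, as currents, to the sum of the graphs of $-d_+\pm d$ over $S^1$.

Since $-d_++d=d_-$, the current $T=[\![V]\!]+[\![A]\!]$ has boundary $[\![\Gamma_1]\!]+[\![\Gamma_2]\!]$, where
$$\Gamma_1=\{(z,-d_+(z)-d(z)):|z|=1\},\qquad\Gamma_2=\{(z,d_-(z)):|z|=2\}.$$
These are disjoint smooth simple closed curves. The current $T$ is calibrated by the Kähler form, so it is area-minimizing.

**The singular set.** Over $S^1\setminus E$ the two sheets of $V$ are distinct. One ends smoothly on $\Gamma_1$. The other continues holomorphically into $A$, by Morera's theorem. So $T$ is regular outside the set
$$\widehat E=\{(\zeta,-d_+(\zeta)):\zeta\in E\}\subset\Gamma_1.$$

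Let $x\in\widehat E$ lie over $\zeta$. Since $F(\zeta)=0$, every neighbourhood of $x$ contains the part $V'$ of $V$ over $D_1\cap\{|z-\zeta|<\epsilon\}$, for small $\epsilon$. This part is connected and has infinite genus.

Suppose $T=T_b+T_0$ near $x$, with additive masses and $\partial T_0=0$. By the constancy theorem, $T_0$ has constant multiplicity on $V'$. This multiplicity is zero, because $V'$ reaches one-sided regular points of $\Gamma_1\setminus\widehat E$. Thus $\operatorname{spt}T_b$ has infinite genus in every neighbourhood of $x$, and $T_b$ is not regular at $x$. Every point of $\widehat E$ is therefore a genuine singularity, and $\dim_H\widehat E=1$.

**A connected boundary.** The set $\operatorname{spt}T\setminus\widehat E$ is a connected smooth surface with boundary. Remove a thin band along an embedded arc joining $\Gamma_1\setminus\widehat E$ to $\Gamma_2$, and round the corners. The remaining current is still calibrated, and it is unchanged near $\widehat E$. Its boundary is one smooth simple closed curve.

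**Uniqueness.** Any other minimizer with this boundary is also calibrated. The difference of the two is then a compactly supported closed rectifiable current of bidimension $(1,1)$, whose support is $\mathcal H^3$-null. By Harvey and Shiffman [HSh], such a current is a holomorphic chain. As $\mathbb C^2$ contains no compact complex curve, the difference is zero. ∎
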